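\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{On the locally univalent Bloch constant and Landau's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\R{\mathbf{R}}
\def\H{\mathbf{H}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\U{\mathbf{U}}
\def\dist{\mathrm{dist}}
\def\Ima{\mathrm{Im}\,}
\def\Rea{\mathrm{Re}\,}
\begin{document}
\maketitle
\begin{abstract}
We prove that the locally univalent Bloch constant is strictly smaller than
Landau's constant. As a corollary, it is smaller than its conjectured value
$\Gamma(1/3)\Gamma(5/6)/\Gamma(1/6)$. The reason is that a universal covering
of a plane region is never extremal among locally univalent functions.

2020 MSC: 30C75, 30C62, 30D45. Keywords: Bloch constant, Landau constant,
locally univalent function, Farey tessellation, quasiconformal deformation.
\end{abstract}

For a function $f$ holomorphic in the unit disk $\U$, let $L(f)$ be the
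supremum of the radii of disks contained in $f(\U)$. Let $B(f)$ be the
supremum of the radii of disks in which some branch of $f^{-1}$ exists.
With the normalization $|f'(0)|=1$, one obtains four classical constants:
$$B=\inf B(f),\qquad L=\inf L(f),$$
$$B_\infty=\inf\{B(f): f'\ \mbox{has no zeros}\},\qquad
B_u=\inf\{B(f): f\ \mbox{is univalent}\}.$$
They are Bloch's constant, Landau's constant, and the locally univalent and
univalent Bloch constants. They satisfy
\begin{equation}\label{chain}
B\leq B_\infty\leq L\leq B_u.
\end{equation}
For the middle inequality, replace $f$ by the universal covering of $f(\U)$.
This does not decrease $|f'(0)|$, and a covering is locally univalent and has
$B(f)=L(f)$.

\medskip\noindent
{\bf Remark.} The first and the last inequalities in (\ref{chain}) are known
to be strict, since $B<0.472$ \cite{AG}, $B_\infty>1/2$ \cite{P},
$L<0.544$ \cite{R} and $B_u>0.56$ \cite{La}. Explicit lower bounds for
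$B_\infty$, slightly greater than $1/2$, are given in \cite{Y} and \cite{CS}.

\medskip
The main example is Rademacher's function \cite{R}. It maps a triangle of the
Farey tessellation conformally onto an equilateral triangle, and extends by
reflections to a universal covering of the complement of a hexagonal lattice.
It shows that
\begin{equation}\label{rad}
B_\infty\leq L\leq L_0:=\frac{\Gamma(1/3)\Gamma(5/6)}{\Gamma(1/6)}
=0.5432\ldots
\end{equation}
Rademacher conjectured that $L=L_0$. The same number has been the best upper
bound and the conjectured value for $B_\infty$; see \cite{M}, \cite{LM},
\cite{Y} for the background. The corresponding candidate for $B$ is due to
Ahlfors and Grunsky \cite{AG}, and some local minimality properties of these
candidates were obtained in \cite{BV}. Recently Zhang \cite{Z} proved that
the function of Ahlfors and Grunsky is not extremal for $B$.

We show here that $B_\infty<L$. So the conjecture $B_\infty=L_0$ is false, and
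all four constants are different. Since the extremal region for $L$ is not
known, we have to improve the universal covering of an arbitrary region.

Our language of trees and ends comes from Eremenko's paper \cite{E}. There, functions are
obtained by uniformizing surfaces assembled from Farey triangles along a
subtree of the Bethe lattice with one or two ends. As a tree has no cycles,
the pieces are subject to no closing conditions. We attach such a tree to a
covering, and change the triangles along a subtree with two rational ends.
Zhang's proof is also variational, and it shows that the third derivative of
the vector field of the variation cannot vanish on all undeformed parts.
Our Lemma~5 and the last step of the proof follow the same pattern.

\bigskip\noindent
{\bf 1. The tessellation of a covering and its tree.}
\medskip

We call a set {\em discrete} if it has no accumulation points in $\C$.
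In this section $E$ is a discrete set which meets every closed disk of
radius $1$, and
$$f:\H\to\C\backslash E$$
is a universal covering, where $\H$ is the upper half-plane.

Consider the open disks which are disjoint from $E$ and have at least three
points of $E$ on the boundary. By Delaunay's construction \cite{D}, the convex
polygons spanned by these boundary points form a locally finite, side-to-side
tiling of the plane. Cutting the polygons by diagonals, we obtain a locally
finite triangulation of $\C$ with vertex set $E$, in which {\em every triangle
has circumradius at most $1$.}

We remove the vertices and lift this triangulation by $f$. The lifted
triangles will again be called {\em triangles}, and their sides will be called
{\em arcs}. To describe them, we use the following standard facts about the
deck group; see, for example, \cite{Be}.

Every point of $E$ has arbitrarily small punctured neighborhoods whose
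preimages are disjoint unions of horodisks. The point at which such a horodisk
touches $\partial\H=\R\cup\{\infty\}$ is fixed by a parabolic deck
transformation, and horodisks over different points of $E$ touch
$\partial\H$ at different points. All fibers of $f$ have the same set
$\Lambda\subset\partial\H$ of accumulation points. It contains all parabolic
fixed points, and since it has more than two points, it has no isolated points.

So each triangle has three distinct {\em vertices}, which belong to $\Lambda$,
and each arc is a crosscut of $\H$ joining two vertices. Let $W$ be one of the
two regions into which an arc divides $\H$. The open arc of $\partial\H$
adjacent to $W$ contains a point of $\Lambda$, namely the third vertex of the
triangle in $W$ which borders on the crosscut. This gives the following
property.

\medskip\noindent
$(*)$ {\em There is an open interval $I\subset\R$ such that $W$ contains an
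upper half-disk around each point of $I$, and the set $\Lambda\cap I$ is
non-empty and has no isolated points.}

\medskip
Join two triangles by an edge when they share an arc. The resulting graph is
connected and has degree $3$. It has no cycles, because every arc separates
$\H$. Thus it is the Bethe lattice $T_3$ of \cite{E}, and combinatorially our
tessellation is the Farey tessellation.

By a {\em path} we mean a sequence $(\Delta_j)_{j\in\Z}$ of distinct triangles
such that $\Delta_{j-1}$ and $\Delta_j$ share an arc $C_j$. The arcs $C_j$ are
the {\em rungs} of the path. The third side of $\Delta_j$ is denoted by
$C_j^*$; it corresponds to an additional edge in the terminology of \cite{E}.
Let $W_j$ be the component of $\H\backslash C_j^*$ which contains no triangle
of the path.

A path is a {\em fan} if all its rungs have a common endpoint, the
{\em center} of the fan. A triangle and one of its vertices determine a fan.
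The images $f(\Delta_j)$ of the triangles of a fan run periodically around a
point of $E$. Each of the two tails of a fan is called a {\em half-fan}.
Half-fans represent the ends of $T_3$ which have rational limits in the sense
of \cite{E}.

The circumradius of a non-degenerate Euclidean triangle is a smooth function of
the lengths of its sides. For a given path, let $\alpha_j$ and $\beta_j$ be the
partial derivatives of this function at the triangle $f(\Delta_j)$ with
respect to the lengths of $f(C_j)$ and $f(C_{j+1})$.

\medskip\noindent
{\bf Lemma 1.} {\em There exist a path which is not a fan, but whose two tails
are half-fans, and a bounded real sequence $(x_j)$, not identically zero, such
that
\begin{equation}\label{lin}
\alpha_jx_j+\beta_jx_{j+1}=0,\qquad j\in\Z.
\end{equation}}

{\em Proof.} For a fan, the coefficients have some period $k$. We put
$\alpha=\alpha_1\cdots\alpha_k$ and $\beta=\beta_1\cdots\beta_k$. Reversing the
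direction of the fan interchanges these two numbers.

Suppose first that $\alpha=\beta=0$ for some fan. Then there are indices $p<q$
with $\beta_p=\alpha_q=0$. The equations (\ref{lin}) with $p<j<q$ are $q-p-1$
equations in the $q-p$ unknowns $x_{p+1},\ldots,x_q$, so they have a non-zero
solution. We set all other $x_j$ equal to $0$. Now we replace the part of the
fan after $\Delta_q$: we leave $\Delta_q$ through $C_q^*$, and continue along a
half-fan centered at an endpoint of this arc. This does not change $\alpha_q$,
so all equations (\ref{lin}) hold for the new path.

In the remaining case, every fan can be directed so that $\beta\neq0$ and
$|\alpha|\leq|\beta|$. Then any value given on a rung extends in the forward
direction, by $x_{j+1}=-\alpha_jx_j/\beta_j$, to a solution of (\ref{lin}).
This solution is bounded, because $|x_{j+k}|\leq|x_j|$. Take two such forward
half-fans with different centers. They represent different ends of $T_3$, since
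two consecutive rungs have only one common endpoint. The path joining these
ends is not a fan. It consists of a finite part $\Delta_1,\ldots,\Delta_N$ and
of two tails, whose triangles and rungs belong to our half-fans and which are
directed away from the finite part. The $N$ equations for the finite part have
a non-zero solution $x_1,\ldots,x_{N+1}$, and we extend it along both
tails. $\Box$

\bigskip\noindent
{\bf 2. Extremal coverings.}
\medskip

From now on our maps are defined in $\H$. Let $H:\H\to\C$ be a quasiregular
local homeomorphism. By the measurable Riemann mapping theorem, $H=F\circ g$,
where $g$ is a quasiconformal homeomorphism of $\H$ onto itself, and $F$ is
holomorphic and locally univalent. We define $B(H)$ as before, using
continuous branches of $H^{-1}$, so that $B(H)=B(F)$. If $H$ is holomorphic
near $z$, then so is $g$, and the {\em conformal radius}
\begin{equation}\label{radius}
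R(H,z)=2\,\Ima g(z)\,\frac{|H'(z)|}{|g'(z)|}
\end{equation}
does not depend on the choice of $g$. It is the modulus of the derivative at
$0$ of the composition of $F$ with a conformal map $\U\to\H$ sending $0$ to
$g(z)$. So the definition of $B_\infty$ gives
\begin{equation}\label{basic}
B(H)\geq B_\infty R(H,z).
\end{equation}

\medskip\noindent
{\bf Definition.} {\em A universal covering $f:\H\to\Omega$ of a region
$\Omega\subset\C$ is {\em extremal} if $B(f)=1$ and $R(f,z_0)=1/B_\infty$ for
some $z_0\in\H$.}

\medskip
Since $R(f,z)$ is invariant under the deck group, an extremal covering
satisfies
\begin{equation}\label{fiber}
R(f,z)=1/B_\infty\quad\mbox{for all}\quad z\in X:=f^{-1}(f(z_0)).
\end{equation}

\medskip\noindent
{\bf Lemma 2.} {\em If $B_\infty=L$, then an extremal covering exists.}

\medskip
{\em Proof.} Take functions $h_n$ holomorphic in $\U$ with $h_n(0)=0$,
$L(h_n)=1$ and $|h_n'(0)|\to1/L$. The definition of $L$, applied to the
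compositions of $h_n$ with automorphisms of $\U$, gives
$(1-|z|^2)|h_n'(z)|\leq1/L$. So a subsequence converges to a function $h$ with
$|h'(0)|=1/L$. By Hurwitz's theorem, every compact subset of $\Omega=h(\U)$
lies in $h_n(\U)$ for large $n$. Hence $\Omega$ contains no disk of radius
greater than $1$. Let $f:\H\to\Omega$ be a universal covering, and $f(z_0)=0$.
By the Schwarz lemma $R(f,z_0)\geq1/L$, and thus
$$1\geq B(f)\geq B_\infty R(f,z_0)\geq B_\infty/L.$$
If $B_\infty=L$, we have equality throughout. $\Box$

\medskip
We will need a version of a classical estimate of Teichm\"uller.

\medskip\noindent
{\bf Lemma 3.} {\em Let $H:\H\to\C$ be a $K$-quasiregular local homeomorphism
which is holomorphic for $|z|>4$. Then
$$R(H,iy)\geq 2y\,|H'(iy)|\exp\left(-64(K-1)/y^2\right),\qquad y\geq6.$$}

{\em Proof.} Choose $g$ in (\ref{radius}) so that $g(iy)=iy$. Let
$v(z)=\log|(z+iy)/(z-iy)|$ be the Green function of $\H$. In the half-disk
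$|z|\leq4$, whose area is $8\pi$, we have $|\nabla v|=2y/|z^2+y^2|\leq4/y$.
For large $M$, the function $v_M=\min(v,M)$ has Dirichlet integral $2\pi M$.
Since $g$ is conformal outside the half-disk, the Dirichlet integral of
$v_M\circ g^{-1}$ is at most
$$2\pi M+128\pi(K-1)/y^2.$$
On the other hand, $v_M\circ g^{-1}$ vanishes on $\partial\H$, and equals $M$
on the set $\{v\geq M'\}$, where $M'=M-\log|g'(iy)|+o(1)$ as $M\to\infty$.
By the Dirichlet principle, its Dirichlet integral is at least
$$2\pi M^2/M'=2\pi\left(M+\log|g'(iy)|+o(1)\right).$$
So $\log|g'(iy)|\leq64(K-1)/y^2$, as required. $\Box$

\medskip\noindent
{\bf Lemma 4.} {\em If $f:\H\to\Omega$ is an extremal covering, then
$E=\C\backslash\Omega$ is discrete.}

\medskip
{\em Proof.} Suppose that $E$ is not discrete. We will push a small piece of
the boundary outward in such a way that no large disk can enter the new part.

\medskip
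1. {\em Magnification.} Some point $a\in\partial\Omega$ is not isolated in $E$.
Otherwise $\partial\Omega$ would be discrete, and the connected set
$\C\backslash\partial\Omega$ would coincide with $\Omega$.

We claim that there are $w_n\in\Omega$ and $a_n,b_n\in E$ such that
\begin{equation}\label{small}
\epsilon_n:=\dist(w_n,E)=|w_n-a_n|\to0,\qquad
\epsilon_n\leq|b_n-a_n|\leq2\epsilon_n.
\end{equation}
Take $w_n^*\in\Omega$ tending to $a$, and let $a_n$ be a point of $E$ nearest
to $w_n^*$. Then $a_n\to a$. If $a_n$ is not isolated in $E$, choose $b_n\in E$
with $0<|b_n-a_n|<|w_n^*-a_n|$, and let $w_n$ be the point of the segment
$[a_n,w_n^*]$ at distance $|b_n-a_n|$ from $a_n$. If $a_n$ is isolated, let
$b_n$ be a nearest point of $E\backslash\{a_n\}$, and let $w_n=(a_n+b_n)/2$;
here $|b_n-a_n|\leq|a-a_n|$. This proves (\ref{small}).

Choose $\zeta_n\in f^{-1}(w_n)$. These points leave every compact subset of
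$\H$. So there are automorphisms $\gamma_n$ of $\H$ and numbers $Y_n\to+\infty$
with $\gamma_n(i)=\zeta_n$ and $\gamma_n(iY_n)=z_0$. We put
$$f_n=\frac{f\circ\gamma_n-a_n}{b_n-a_n},\qquad\Omega_n=f_n(\H),\qquad
r_n=\frac1{|b_n-a_n|}\to\infty.$$
Then $\Omega_n$ contains no disk of radius greater than $r_n$, and
\begin{equation}\label{ext}
2Y_n|f_n'(iY_n)|=r_n/B_\infty.
\end{equation}
The functions $f_n$ omit $0$ and $1$, and $|f_n(i)|\leq1$. The branch of
$f_n^{-1}$ sending $f_n(i)$ to $i$ exists in the disk of radius $1/2$ about
$f_n(i)$, so $|f_n'(i)|\geq1/4$ by the Schwarz lemma. By the theorems of Montel
and Hurwitz, we may assume that $f_n$ converges locally uniformly to a locally
univalent holomorphic function $F$ in $\H$.

\medskip
2. {\em The gain.} For small $s\in(0,1/5)$, let
$$\phi(z)=z+s\,k(z),\qquad k(z)=\frac{z+3i}{(z+i)^2}.$$
We have $k'(z)=-(z+5i)/(z+i)^3$, so $|k'|\leq5$ and $\phi'\neq0$ for
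$\Ima z\geq0$. On the real line, $\Ima k(x)=(x^2-3)/(x^2+1)^2$, which is
positive for $|x|\geq2$. Let
$$\sigma=\{z:|z|=2,\ \Ima z\geq0\},\qquad Z=\{z:2\leq|z|\leq4,\ \Ima z\geq0\}.$$
Near the ends of $\sigma$ we have $\Ima k>0$, and on the rest of $\sigma$ the
function $\Ima z$ has a positive lower bound. So we can fix $s$ such that
$\Ima\phi>0$ on $\sigma$. By the minimum principle,
$$\phi(z)\in\H\quad\mbox{for}\quad|z|\geq2,\ \Ima z\geq0.$$
On the imaginary axis, for $y\geq2$,
$$\phi(iy)=i\left(y-s\frac{y+3}{(y+1)^2}\right),\qquad
\phi'(iy)=1+s\frac{y+5}{(y+1)^3}\geq1+\frac{s}{y^2}.$$
Choose $y_n>Y_n$ with $\phi(iy_n)=iY_n$. Then (\ref{ext}) gives, for large $n$,
\begin{equation}\label{gain}
2y_n|(f_n\circ\phi)'(iy_n)|\geq\left(1+\frac{s}{y_n^2}\right)
\frac{r_n}{B_\infty}.
\end{equation}

3. {\em Filling in the half-disk.} The function $f_n\circ\phi$ is not defined
in the whole half-disk $|z|<2$, and we replace it there. The function
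$F_1=F\circ\phi$ is holomorphic and locally univalent near the compact set $Z$,
and $f_n\circ\phi\to F_1$ uniformly in a neighborhood of $Z$. Fix $c>0$ such
that $|F_1'|\geq2c$ on $Z$, and the closed $2c$-neighborhood of $F_1(Z)$ lies
in $F(\H)$. For large $n$ this neighborhood lies in $\Omega_n$.

For every $\delta\in(0,c)$ there is an entire function $G$ without critical
points such that
\begin{equation}\label{G1}
|G-F_1|+|G'-F_1'|<\delta\quad\mbox{on}\quad Z,
\end{equation}
\begin{equation}\label{G2}
|G''|>4|G'|^2/c\quad\mbox{on}\quad\sigma.
\end{equation}
Indeed, take a branch of $\log F_1'$ near $Z$, and put
$h=\log F_1'+\eta\,(2/z)^m$, where $\eta>0$ and $m$ is a positive integer.
The added term has modulus at most $\eta$ on $Z$, and its derivative has
modulus $m\eta/2$ on $\sigma$. Runge's theorem, applied in a neighborhood of
$Z$, gives a polynomial $P$ with $|P-h|+|P'-h'|<\eta$ on $Z$. Define $G$ by
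$G'=e^P$ and $G(3i)=F_1(3i)$. If $\eta$ is small, then (\ref{G1}) holds for
every $m$. Inequality (\ref{G2}) means that $|P'|>4|G'|/c$, so it holds when
$m$ is large.

Fix a smooth function $\chi$ with values in $[0,1]$, equal to $0$ for
$|z|\leq3$ and to $1$ for $|z|\geq4$, and set
$$H_n=(1-\chi)\,G+\chi\cdot(f_n\circ\phi).$$
For large $n$ we have $|H_n-F_1|<\delta$ on $Z$. The first derivatives of
$H_n-F_1$ are at most $C\delta$ on $Z$, where $C$ depends only on $\chi$.
Outside $Z$, the map $H_n$ is holomorphic and has no critical points. So we can
fix $\delta$, and with it $G$, such that for all large $n$ the map
$H_n:\H\to\C$ is a $K$-quasiregular local homeomorphism with $64(K-1)<s/2$.
Now Lemma~3 and (\ref{gain}) give
\begin{equation}\label{better}
R(H_n,iy_n)>r_n/B_\infty.
\end{equation}
By the choice of $c$, we also have
\begin{equation}\label{inside}
H_n(z)\in\Omega_n\ \ \mbox{for}\ \ |z|\geq2,\qquad
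\dist\left(H_n(\sigma),\C\backslash\Omega_n\right)\geq c.
\end{equation}

4. {\em No larger disks appear.} By (\ref{basic}) and (\ref{better}), a
continuous branch $\psi$ of $H_n^{-1}$ exists in some open disk $D$ of radius
$r>r_n$. We claim that
\begin{equation}\label{barrier}
w\in D,\ \ \psi(w)\in\sigma\quad\Longrightarrow\quad\dist(w,\partial D)<c.
\end{equation}
Suppose that $\psi(w)\in\sigma$ and that the open disk $D'$ of radius $c$ about
$w$ lies in $D$. In the half-ring $2\leq|z|\leq3$ we have $H_n=G$ and
$|G'|>c$. So the $\psi$-image of a radius of $D'$ cannot cross this half-ring,
and $\psi(D')\subset\{|z|<3\}$. Thus $\psi$ is a holomorphic univalent branch
of $G^{-1}$ in $D'$. Bieberbach's inequality $|a_2|\leq2$ gives
$$\frac{|G''(\psi(w))|}{|G'(\psi(w))|^2}=\left|\frac{\psi''(w)}{\psi'(w)}\right|
\leq\frac4c,$$
contrary to (\ref{G2}). This proves (\ref{barrier}).

Let $w_0$ be the center of $D$, and $D_0$ the concentric disk of radius $r-c$.
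By (\ref{barrier}), the connected set $\psi(D_0)$ does not meet $\sigma$.
We take $n$ so large that $r_n-c>\max_{|z|\leq2}|G(z)|$. Then $\psi(D_0)$
cannot lie in $\{|z|<2\}$, and therefore $|\psi(w_0)|>2$.

Since $r>r_n$, there is a point $e\in D\backslash\Omega_n$, and
$|\psi(e)|<2$ by (\ref{inside}). So the segment $[w_0,e]$ contains a point $w$
with $\psi(w)\in\sigma$. Using (\ref{inside}) again, we obtain
$$\dist(w,\partial D)>|w-e|\geq c,$$
which contradicts (\ref{barrier}). $\Box$

\bigskip\noindent
{\bf 3. Deformation along a path and the main result.}
\medskip

Suppose that $f:\H\to\Omega$ is an extremal covering. The set
$E=\C\backslash\Omega$ is discrete by Lemma~4, and it meets every closed disk
of radius $1$ because $B(f)=1$. So Section~1 applies. We fix a path
$(\Delta_j)$ and a sequence $(x_j)$ as in Lemma~1.

For small real $t$, of either sign, we assign lengths to the arcs. The rung
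$C_j$ receives the length of $f(C_j)$ plus $tx_j$, and every other arc $C$
receives the length of $f(C)$. Both tails of the path are half-fans, so there
are only finitely many different Euclidean triangles $f(\Delta_j)$. As the
$x_j$ are bounded, the new lengths satisfy the strict triangle inequalities,
and all estimates below are uniform in $j$.

For each triangle $\Delta$ we choose an orientation-preserving real affine map
$A_{\Delta,t}$ which sends $f(\Delta)$ to a triangle with the assigned side
lengths. We begin with $\Delta_0$, and take $A_{\Delta_0,t}$ smooth in $t$ and
equal to the identity for $t=0$. Once the map is chosen for a triangle, there
is exactly one choice for an adjacent triangle such that the two maps agree on
the image of the common side. Since $T_3$ is a tree, this defines all
$A_{\Delta,t}$ consistently. We put
$$f_t=A_{\Delta,t}\circ f\quad\mbox{on}\quad\Delta.$$
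Adjacent triangles are mapped to opposite sides of the image of their common
arc, so $f_t:\H\to\C$ is a local homeomorphism. We have $f_0=f$. On each region
$W_j$, the map $f_t$ is the composition of $f$ with a Euclidean motion.

We claim that
\begin{equation}\label{second}
B(f_t)\leq1+O(t^2),\qquad t\to0.
\end{equation}
By (\ref{lin}), the circumradius $\rho$ of every triangle $f_t(\Delta)$ is at
most $1+O(t^2)$. Let $z$ be a point of $\Delta$ or of one of its sides, and
write $w=f_t(z)$ as a convex combination $\sum m_kv_k$ of the vertices of
$f_t(\Delta)$. If $o$ is the circumcenter, then
$$\sum m_k|v_k-w|^2\leq\sum m_k|v_k-o|^2=\rho^2.$$
So $|v_k-w|\leq\rho$ for some $k$. The lift of the segment $[w,v_k)$ starting
at $z$ tends to $\partial\H$. Hence the branch of $f_t^{-1}$ sending $w$ to $z$
does not exist in any disk about $w$ of radius greater than $\rho$. This proves
(\ref{second}).

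Now we compute the first variation. Let $\xi=\partial f_t/\partial t$ at
$t=0$. This function is continuous in $\H$, and on each triangle it is a real
affine function of $f$. On $W_j$ we have
\begin{equation}\label{motion}
\xi=\lambda_jf+\nu_j,\qquad\lambda_j\in i\R,\quad\nu_j\in\C.
\end{equation}
Let $\kappa_j$ be the coefficient of $\overline f$ in the expression of $\xi$
on $\Delta_j$. The Beltrami coefficient of $A_{\Delta_j,t}$ is one of finitely
many smooth functions of $(tx_j,tx_{j+1})$, so it equals $t\kappa_j+O(t^2)$
with bounded $\kappa_j$. Therefore the Beltrami coefficient of $f_t$ is
$\mu_t=t\mu+O(t^2)$ in $L^\infty$, where
$$\mu=\kappa_j\overline{f'}/f'\ \ \mbox{on}\ \ \Delta_j,\qquad
\mu=0\ \ \mbox{on all}\ \ W_j.$$
Notice that $\xi_{\bar z}=\mu f'$.

We extend $\mu_t$ and $\mu$ to the lower half-plane by reflection. Let $g_t$ be
the quasiconformal homeomorphism of $\C$ with coefficient $\mu_t$ which fixes
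$0$ and $1$. It commutes with complex conjugation and maps $\H$ onto itself.
By the theorem of Ahlfors and Bers on dependence on a parameter \cite{AB},
\cite[Chap.~V]{A}, the limit
$$V(z)=\lim_{t\to0}\frac{g_t(z)-z}{t}$$
exists locally uniformly in $\C$, and $V_{\bar z}=\mu$ in the sense of
distributions. In our case $V(\bar z)=\overline{V(z)}$.

\medskip\noindent
{\bf Lemma 5.} {\em On each $W_j$, the function $V$ coincides with a real
polynomial $Q_j$ of degree at most $2$.}

\medskip
{\em Proof.} In $W_j$, the maps $f_t$ and $g_t$ are holomorphic, and
$|f_t'|=|f'|$. So (\ref{radius}) gives, for $z\in W_j$,
$$\log\frac{R(f_t,z)}{R(f,z)}=t\,u(z)+o(t),\qquad\mbox{where}\quad
u(z)=\frac{\Ima V(z)}{\Ima z}-\Rea V'(z).$$
If $z\in X\cap W_j$, then the left side is at most $O(t^2)$, by (\ref{basic}),
(\ref{fiber}) and (\ref{second}). As $t$ can have either sign, we conclude that
\begin{equation}\label{zero}
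u=0\quad\mbox{on}\quad X\cap W_j.
\end{equation}

Let $I$ be the interval which $(*)$ assigns to $W_j$. The extended coefficient
$\mu$ vanishes near $I$, so $V$ is holomorphic near $I$, and it is real on $I$.
By Taylor's formula, locally uniformly for $x\in I$,
$$u(x+iy)=\left(V'(x)-\frac{y^2}{6}V'''(x)\right)
-\left(V'(x)-\frac{y^2}{2}V'''(x)\right)+O(y^4),$$
that is, $u(x+iy)/y^2=V'''(x)/3+O(y^2)$. Every point of $\Lambda\cap I$ is a
limit of points of $X\cap W_j$. So (\ref{zero}) shows that $V'''=0$ on
$\Lambda\cap I$. This set has an accumulation point in $I$. Hence
$V'''\equiv0$ in $W_j$, and the resulting polynomial is real on $I$. $\Box$

\medskip\noindent
{\bf Theorem 1.} {\em There are no extremal coverings, and consequently
$$B_\infty<L.$$}

{\em Proof.} Suppose that $f$ is an extremal covering, and let $\xi$ and $V$ be
as above.

\medskip
1. Since $\xi_{\bar z}=\mu f'=f'V_{\bar z}$, Weyl's lemma shows that
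$\xi-f'V$ is holomorphic in $\H$. By (\ref{motion}) and Lemma~5,
$$\xi-f'V=\lambda_jf+\nu_j-Q_jf'$$
in $W_j$. Both sides are holomorphic in $\H$, so this identity holds in all of
$\H$, for every $j$. Subtracting the identities with indices $j$ and $0$, we
obtain
\begin{equation}\label{ode}
Qf'=\lambda f+\nu,
\end{equation}
where $Q=Q_j-Q_0$, $\lambda=\lambda_j-\lambda_0$ and $\nu=\nu_j-\nu_0$.

As $Q$ is real and of degree at most $2$, the flow of the equation
$\dot z=Q(z)$ consists of automorphisms of $\H$. By (\ref{ode}), $f$ maps its
trajectories to trajectories of $\dot w=\lambda w+\nu$. So $\Omega=f(\H)$ is
invariant under the second flow, and then so is $E$. The set $E$ is discrete,
so each of its points is fixed by this flow. Since $E$ is infinite,
$\lambda=\nu=0$. Thus the function
$$\xi_0=\xi-\lambda_0f-\nu_0$$
vanishes on all $W_j$, and by continuity on all arcs $C_j^*$.

\medskip
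2. On each triangle, $\xi_0$ is a real affine function of $f$, so it has a
limit at each vertex. Two adjacent triangles give the same limit at an endpoint
of their common side. Let $v$ be a vertex of some $\Delta_j$. Move along the
path in both directions, crossing rungs as long as they end at $v$. The path is
not a fan, so in at least one direction we come to a triangle $\Delta_l$ whose
side $C_l^*$ ends at $v$. Hence the limit of $\xi_0$ at $v$ is $0$.

It follows that $\xi_0=0$ on every $\Delta_j$. So on the whole path
$\xi=\lambda_0f+\nu_0$, where $\lambda_0$ is purely imaginary. Then the length
of $f_t(C_j)$ has derivative $0$ at $t=0$. This means that $x_j=0$ for all $j$,
contrary to Lemma~1.

So extremal coverings do not exist, and $B_\infty<L$ follows from Lemma~2 and
(\ref{chain}). $\Box$

\medskip
Combining the theorem with (\ref{rad}) and with the Remark after
(\ref{chain}), we obtain the following.

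\medskip\noindent
{\bf Corollary.} {\em We have $B<B_\infty<L<B_u$, and
$$B_\infty<\frac{\Gamma(1/3)\Gamma(5/6)}{\Gamma(1/6)}.$$}

\bigskip\noindent
{\bf 4. Rademacher's function.}
\medskip

When $E$ is a hexagonal lattice, the tessellation of Section~1 is the Farey
tessellation itself. All numbers $\alpha_j$ and $\beta_j$ are equal, so
$x_j=(-1)^j$ solves (\ref{lin}) on every path: the rungs are alternately
lengthened and shortened. The second inequality of the Corollary needs only
this case, and does not use Lemmas 2--4. The inequality $B_\infty<L$ is
stronger, and it does not depend on whether the hexagonal lattice is extremal
for $L$.

The deformation treats triangles lying over the same Euclidean triangle
differently. So $f_t$ need not be a covering, and we have no estimate for the
disks contained in its image. For this reason the argument neither proves nor
disproves Rademacher's conjecture $L=L_0$. The proof is by contradiction, and
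it gives no numerical lower bound for $L-B_\infty$.

\end{document}
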